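\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Hm}{{\mathcal H}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mo}{\operatorname{mo}}

\begin{document}

\title{Boundary regularity of minimizing harmonic maps\\ with continuous and VMO data}
\author{Claude}
\date{Autonomous unpublished manuscript}
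\maketitle

\begin{abstract}
We prove that an energy minimizing map from a bounded $C^2$ domain in $\R^n$, $n\ge3$, into a closed simply connected manifold has no singularities near the boundary if its trace is merely continuous, or has vanishing mean oscillation. For an arbitrary trace we bound the size of the singular set by a nonlocal integral which ignores all oscillations below a fixed threshold.
\end{abstract}

\section{Introduction and main results}

In this paper we extend the boundary regularity theorem of Schoen and Uhlenbeck to rough boundary data. They proved in \cite{SU2} that the singularities of an energy minimizing map stay away from the boundary when the boundary values are of class $C^{2,\alpha}$; see also \cite{JM}. Hardt and Lin \cite{HL,HL2} treated Lipschitz data. For maps from a three-dimensional domain to $S^2$, Almgren and Lieb \cite{AL} reached data in $W^{1,2}$, and they bounded the number of singularities by the Dirichlet integral of the boundary map. Mazowiecka, Mi\'skiewicz and Schikorra \cite{MMS} extended these results to all dimensions $n$, to targets with finite fundamental group, and to data in $W^{s,p}$ with $\frac12<s\le1$ and $sp=n-1$.

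Each of these hypotheses bounds the scaled energy $r^{2-n}\int_{B_r}|\n u|^2$ on balls centred at the boundary, and the proofs depend on this bound. For continuous data the scaled energy may be unbounded, even for harmonic functions. Continuous data have been treated for maps with range in a convex ball \cite{ACM}, and for $n=2$, where the energy is scale invariant \cite{MS}. For data that are small in $L^\infty$ or BMO, particular solutions of the harmonic map system were constructed in \cite{DK}. To our knowledge it has remained open whether, for $n\ge3$, a minimizer with continuous boundary values and unrestricted range is continuous at the boundary, even when the target is a round sphere. We prove that it is, in every dimension and for every closed simply connected target.

Let $\Om\subset\R^n$, $n\ge3$, be a bounded $C^2$ domain. Let $d(x)=\dist(x,\partial\Om)$, and let $\sigma$ be the surface measure on $\partial\Om$. Throughout, $\N\subset\R^L$ is a smooth, compact, connected and simply connected manifold without boundary. We call $u\in W^{1,2}(\Om,\N)$ a \emph{minimizer} if
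\[
\int_\Om|\n u|^2dx\le\int_\Om|\n v|^2dx
\]
for all $v\in W^{1,2}(\Om,\N)$ with the same trace. We denote this trace by $g$, and its harmonic extension by $h:\Om\to\R^L$. The set $\sing u$ consists of the points of $\Om$ which have no neighbourhood where $u$ is smooth.

For $y\in\partial\Om$ put $\Gamma_r(y)=\partial\Om\cap B_r(y)$, and define the mean oscillation of $g$ by
\[
\mo(y,r)=\frac1{\sigma(\Gamma_r(y))^2}\int_{\Gamma_r(y)}\int_{\Gamma_r(y)}|g(z)-g(z')|\,d\sigma(z)\,d\sigma(z').
\]
Thus $g\in\mathrm{VMO}$ means that $\mo(y,r)\to0$ as $r\to0$, uniformly in $y$. The letter $\g$ denotes positive constants determined by $\Om$ and $\N$, not necessarily the same at each occurrence.

\begin{theorem}\label{thm1}
For every $\tau>0$ there is $\eta\in(0,1)$, depending only on $\tau$, $\Om$ and $\N$, with the following property. Let $u$ be a minimizer, $y_0\in\partial\Om$ and $0<\rho\le1$. Suppose that
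\[
\mo(y,r)\le\eta\qquad\text{for all } y\in\Gamma_\rho(y_0),\ 0<r\le\rho .
\]
Then $u$ is smooth in $\Om\cap B_{\eta\rho}(y_0)$, and in this set
\[
|u(x)-h(x)|+d(x)\,|\n u(x)|\le\tau .
\]
\end{theorem}

Neither the energy of $u$ nor any Sobolev norm of $g$ enters the constants. Since $\tau$ is arbitrary, we obtain the following statement.

\begin{corollary}\label{cor}
Let $u$ be a minimizer.
\begin{enumerate}
\item[(i)] If $g\in\mathrm{VMO}$, then $\sing u$ is a compact subset of $\Om$, and $|u-h|+d\,|\n u|\to0$ uniformly as $d\to0$.
\item[(ii)] If $g$ is continuous at $y_0\in\partial\Om$, then $\sing u$ does not accumulate at $y_0$, and $u(x)\to g(y_0)$ as $x\to y_0$.
\end{enumerate}
In particular, if $g$ is continuous, then $u$ is continuous in a neighbourhood of $\partial\Om$ in $\overline\Om$.
\end{corollary}

The second theorem puts no regularity assumption on $g$. It shows that only the large oscillations of $g$ can create singularities. We measure them by a functional of Bourgain--Brezis--Nguyen type \cite{BBN,Ng},
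\[
\G_\delta(g)=\iint_{\{(y,z)\in\partial\Om\times\partial\Om\,:\,|g(y)-g(z)|>\delta\}}\frac{d\sigma(y)\,d\sigma(z)}{|y-z|^{n+1}} .
\]

\begin{theorem}\label{thm2}
There are $\delta,\g>0$, depending only on $\Om$ and $\N$, such that every minimizer satisfies
\[
\Hm^{n-3}(\sing u)\le\g\,\G_\delta(g).
\]
\end{theorem}

Both proofs rest on an energy estimate on the set where $|u-h|^2$ exceeds the variance of $g$ with respect to harmonic measure (Lemma~\ref{main}). We show that the uncontrolled part of the energy lies outside this set. The estimate is obtained by truncation at a level which is chosen in dependence on the solution, as is done in the technique of Kilpel\"ainen and Mal\'y \cite{KM}. We also use the projection method of Hardt, Kinderlehrer and Lin \cite{HKL,HL}, a variant of the subharmonicity argument for maps of small range \cite{HKW}, and the blow-up scheme of \cite{SU2,AL}. That the harmonic extension of a VMO map stays close to the target near the boundary is known from the work of Brezis and Nirenberg \cite{BN}.

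\begin{remark}
1. The quantity $\G_\delta(g)$ is finite for every continuous $g$, and it vanishes if the oscillation of $g$ is at most $\delta$. For maps $g:S^2\to S^2$ it is known to control the degree \cite{BBN}, that is, the number of singularities counted with signs. Theorem~\ref{thm2} bounds their total number. Bounds in terms of Sobolev norms follow from it; see Section~\ref{appl}.

2. Theorem~\ref{thm1} needs some restriction on $\pi_1(\N)$. Indeed, let $\Om$ be a ball, and let $f\not\equiv0$ be a harmonic function, smooth in $\overline\Om$, which vanishes on $\Gamma_\rho(y_0)$. The minimizers $e^{i\lambda f}:\Om\to S^1$ violate the conclusion for large $\lambda$. If $\pi_1(\N)$ is finite and $\Om$ is simply connected, then a minimizer lifts to a minimizer with values in the compact universal cover (see \cite{BC}), and our results apply to the lift and its trace. We do not settle whether Corollary~\ref{cor} holds for every closed target.
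\end{remark}

Section~\ref{int} is devoted to the truncated energy estimate. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{pf1} and~\ref{pf2}. In Section~\ref{appl} we apply them to H\"older and Sobolev data.

\section{Integral estimates of minimizers}\label{int}

\subsection{Auxiliary facts}

Let $\K$ be the convex hull of $\N$. The next lemma is the projection construction of \cite[Section~6]{HL}; see also \cite{HKL}. It is the only place where simple connectedness is used.

\begin{lemma}\label{proj}
Let $G\subset\R^n$ be a bounded Lipschitz domain, and let $z\in W^{1,2}(G,\K)$ have an $\N$-valued trace. Then there is $v\in W^{1,2}(G,\N)$ with the same trace such that $v=z$ a.e.\ on $\{z\in\N\}$ and
\[
\int_{\{z\notin\N\}}|\n v|^2dx\le\g\int_{\{z\notin\N\}}|\n z|^2dx,\qquad \g=\g(\N).
\]
\end{lemma}

Indeed, \cite{HL} provides singular retractions $P_a$ onto $\N$, indexed by the points $a$ of a small ball in $\R^L$. They are uniformly Lipschitz near $\N$ and satisfy $\sup_{q\in\K}\int|\n P_a(q)|^2da<\infty$. One takes $v=P_a\circ z$, with $a$ chosen by Fubini's theorem applied on $\{z\notin\N\}$.

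Let $u$ be a minimizer in $G$. Let $z\in W^{1,2}(G,\K)$ have the same trace as $u$, and let $z=u$ outside a measurable set $S$. Comparing $u$ with the map $v$ of Lemma~\ref{proj}, we get
\begin{equation}\label{quasi}
\int_S|\n u|^2dx\le\g\int_S|\n z|^2dx .
\end{equation}

We combine this with the iteration lemma \cite[Lemma~1.1]{GG}. It states that if $\Phi\ge0$ is bounded on $[a_0,a_1]$, $0\le\theta<1$, $A,B\ge0$, and
$\Phi(a)\le\theta\Phi(a')+A(a'-a)^{-2}+B$ for all $a_0\le a<a'\le a_1$, then
\begin{equation}\label{iter}
\Phi(a_0)\le C(\theta)\big(A(a_1-a_0)^{-2}+B\big).
\end{equation}

Let $b\in\K$, and let $B_{2r}$ be a ball such that either $B_{2r}\subset G$, or $u=b$ on $\partial G\cap B_{2r}$. In \eqref{quasi} take $z=u-\zeta(u-b)$ with a cut-off function $\zeta$. Hole filling and \eqref{iter} give the Caccioppoli inequality
\begin{equation}\label{cacc}
\int_{G\cap B_r}|\n u|^2dx\le\frac{\g}{r^2}\int_{G\cap B_{2r}}|u-b|^2dx .
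\end{equation}
The constants in \eqref{quasi} and \eqref{cacc} do not depend on $G$. In particular, a minimizer in $\Om$ satisfies the universal bound of \cite{HKL},
\begin{equation}\label{univ}
\int_{B_{d(x)/2}(x)}|\n u|^2\le\g\,d(x)^{n-2},\qquad x\in\Om .
\end{equation}

We shall use four further results on minimizers.
\begin{enumerate}
\item[(A)] \emph{Small energy regularity} \cite{SU1,Si}. If $u$ is a minimizer in $B_r$ and $e=r^{2-n}\int_{B_r}|\n u|^2$ is less than a constant depending on $n$ and $\N$, then $u$ is smooth in $B_{r/2}$, and $r^2|\n u|^2\le\g e$ there.
\item[(B)] \emph{Compactness} \cite{Lu,Si}. A sequence of minimizers with locally bounded energy in an open set has a subsequence which converges strongly in $W^{1,2}_{\rm loc}$. The limit is a minimizer in every ball compactly contained in that set.
\item[(C)] \emph{Absence of boundary tangent maps} \cite{SU2}, \cite[Theorem~5.7]{HL}. A minimizer in the half-ball $B_1^+$ which is homogeneous of degree zero and constant on the flat part of the boundary is constant.
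\item[(D)] \emph{Interior measure bound} \cite[Theorem~1.6]{NV}. If $u$ is a minimizer in $B_{2r}$ and $r^{2-n}\int_{B_{2r}}|\n u|^2\le\Lambda$, then $\Hm^{n-3}(\sing u\cap B_r)\le C(n,\N,\Lambda)\,r^{n-3}$.
\end{enumerate}

\subsection{The variance of the boundary data}

From now on $u$ is a minimizer in $\Om$. Let $\omega_x$ be the harmonic measure of $\Om$, so that $h(x)=\int g\,d\omega_x\in\K$. Set
\begin{equation}\label{V}
V(x)=\int|g-h(x)|^2d\omega_x=\frac12\iint|g(y)-g(z)|^2d\omega_x(y)\,d\omega_x(z),
\qquad Z_\eps=\{x\in\Om: V(x)>\eps^2\}.
\end{equation}
The function $V$ is the one that defines Garsia's norm on BMO. We have $V=H-|h|^2$, where $H$ is the harmonic extension of $|g|^2$. Hence $V\in W^{1,2}_0(\Om)$, $0\le V\le\g$, and $\Delta V=-2|\n h|^2$.

\begin{lemma}\label{var}
In $\Om$ we have
\begin{equation}\label{Vest}
\dist(h,\N)^2\le V,\qquad |\n h|^2\le\g\,\frac V{d^2},\qquad |\n V|\le\g\,\frac Vd .
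\end{equation}
Moreover, there is $\g_0=\g_0(n)\ge1$ such that
\begin{equation}\label{harn}
V(x)>\g_0\eps^2\quad\Longrightarrow\quad B_{d(x)/2}(x)\subset Z_\eps .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality holds because $g$ takes values in $\N$. Fix $x\in\Om$. The function
\[
Q(y)=\int|g-h(x)|^2d\omega_y=V(y)+|h(y)-h(x)|^2
\]
is nonnegative and harmonic, with $Q(x)=V(x)$ and $\n Q(x)=\n V(x)$. This gives the third inequality. By Harnack's inequality, $|h-h(x)|^2\le Q\le\g V(x)$ in $B_{d(x)/2}(x)$, which gives the second. For $y$ in this ball Harnack's inequality also yields
$V(x)\le\int|g-h(y)|^2d\omega_x\le\g_0V(y)$, and \eqref{harn} follows.
\end{proof}

Now put
\[
w=u-h,\qquad \psi=|w|^2-V\in W^{1,2}_0(\Om)\cap L^\infty(\Om).
\]
By \eqref{Vest},
\begin{equation}\label{gradpsi}
|\n\psi|^2\le\g|w|^2\Big(|\n u|^2+\frac V{d^2}\Big)+\g\frac{V^2}{d^2}\le\g\Big(|\n u|^2+\frac V{d^2}\Big).
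\end{equation}
The map $u$ is a weak solution of the harmonic map system. Therefore $|\Delta u|\le\kappa|\n u|^2$ for some $\kappa=\kappa(\N)\ge1$, and the system may be tested with bounded maps from $W^{1,2}_0(\Om,\R^L)$.

\begin{lemma}\label{sub}
For every nonnegative $\phi\in W^{1,2}_0(\Om)\cap L^\infty(\Om)$,
\[
\int_\Om\n\psi\cdot\n\phi\,dx+\int_\Om\big(1-2\kappa|w|\big)|\n u|^2\phi\,dx\le0 .
\]
\end{lemma}

\begin{proof}
Testing the equation $\Delta w=\Delta u$ with $\phi w$, we find
\[
\int_\Om\n|w|^2\cdot\n\phi\,dx\le\int_\Om\big(2\kappa|w||\n u|^2-2|\n w|^2\big)\phi\,dx .
\]
Also $\int\n V\cdot\n\phi=2\int|\n h|^2\phi$. Subtract, and use $2|\n w|^2+2|\n h|^2\ge|\n u|^2$.
\end{proof}

\subsection{Main lemma}

In this subsection $B_r$ is centred at a fixed point of $\partial\Om$, and $\Om_r=\Om\cap B_r$.

\begin{lemma}\label{main}
There are $\eps_0,\g>0$, depending only on $\Om$ and $\N$, such that for all $R>0$
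\begin{equation}\label{mainest}
\int_{\Om_R\cap\{\psi>0\}}\big(|\n u|^2+|\n\psi|^2\big)dx\le\g R^{n-2}+\g\int_{Z_{\eps_0}\cap B_{3R}}\frac{dx}{d^2}.
\end{equation}
If $\Om\subset B_R$, the term $\g R^{n-2}$ can be omitted.
\end{lemma}

\begin{proof}
Let $l=1/(32\kappa^2)$. We shall choose an integer $m\ge1$, and then $\eps_0$ subject to
\begin{equation}\label{eps0}
\g_0\eps_0^2\le2^{-m-1}l .
\end{equation}
Until they are chosen, $\g$ does not depend on $m$ or $\eps_0$. Let $D$ be the last integral in \eqref{mainest}; we may assume that it is finite.

Let $k\ge2^{-m-1}l$. By the Besicovitch theorem, the set $\Om_{2R}\cap\{V>k\}$ is covered, with bounded overlap, by balls $B_{d(x)/2}(x)$ centred in it. These balls lie in $Z_{\eps_0}\cap B_{3R}$ by \eqref{harn} and \eqref{eps0}. So \eqref{univ} gives
\begin{equation}\label{bad}
\int_{\Om_{2R}\cap\{V>k\}}\big(|\n u|^2+d^{-2}\big)dx\le\g D,\qquad k\ge2^{-m-1}l .
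\end{equation}

Define
\[
E(r)=\int_{\Om_r\cap\{\psi>l/2\}}\big(|\n u|^2+|\n\psi|^2\big)dx ,
\]
which is a bounded function of $r$. Fix $R\le r<s\le2R$, and set
\[
r_1=r+\tfrac13(s-r),\qquad r_2=r+\tfrac23(s-r),\qquad M=E(s)+\frac{R^n}{(s-r)^2}+D .
\]

\emph{Step 1: the low levels of $\psi$.} For $0<k\le l/2$ let
\[
f_k(t)=\min\{t_+/k,\ 1,\ 2(1-t/l)_+\},\qquad F_k(t)=\int_0^tf_k ,
\]
so that $0\le F_k\le l$. Take $\zeta\in C_0^\infty(B_s)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{r_2}$ and $|\Delta\zeta|\le\g(s-r)^{-2}$. We apply Lemma~\ref{sub} with $\phi=f_k(\psi)\zeta$.

At the points where $\phi>0$ and $V\le l$ we have $|w|^2=\psi+V\le2l$, and therefore $1-2\kappa|w|\ge\frac12$. Since $F_k(\psi)\in W^{1,2}_0(\Om)$, we also have
$\int f_k(\psi)\n\psi\cdot\n\zeta=-\int F_k(\psi)\Delta\zeta$. Hence
\begin{multline*}
\frac1k\int_{\{0<\psi<k\}}|\n\psi|^2\zeta\,dx+\frac12\int_\Om f_k(\psi)|\n u|^2\zeta\,dx\\
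\le\frac2l\int_{\{\psi>l/2\}}|\n\psi|^2\zeta\,dx+l\int_\Om|\Delta\zeta|\,dx+\g\int_{\{V>l\}}|\n u|^2\zeta\,dx .
\end{multline*}
By \eqref{bad} the right hand side is at most $\g M$. The first term on the left gives
\begin{equation}\label{low1}
\int_{\Om_{r_2}\cap\{0<\psi<k\}}|\n\psi|^2dx\le\g kM,\qquad 0<k\le l/2 .
\end{equation}
Letting $k\to0$ in the second term, we get
\begin{equation}\label{low2}
\int_{\Om_{r_2}\cap\{0<\psi\le l/2\}}|\n u|^2dx\le\g M .
\end{equation}

\emph{Step 2: choice of the level.} The sets $\{k<\psi\le2k\}$ with $k=2^{-j}l$, $j=2,\dots,m+1$, are disjoint and contained in $\{0<\psi\le l/2\}$. By \eqref{low2} we can fix one of these values of $k$ so that
\begin{equation}\label{layer}
\int_Y|\n u|^2dx\le\frac{\g M}m,\qquad\text{where } Y=\Om_{r_1}\cap\{k<\psi\le2k\}.
\end{equation}

Recall Hardy's inequality: $\int_\Om\phi^2d^{-2}\le\g\int_\Om|\n\phi|^2$ for $\phi\in W^{1,2}_0(\Om)$. We apply it to $\min\{\psi_+/k,1\}$ multiplied by a cut-off function which equals $1$ on $B_{r_1}$ and is supported in $B_{r_2}$. By \eqref{low1}, the integral of $d^{-2}$ over $\Om_{r_1}\cap\{\psi>k\}$ is at most $\g M/k$. Since $V\le\eps_0^2$ outside $Z_{\eps_0}$, it follows that
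\begin{equation}\label{hardy}
\int_{\Om_{r_1}\cap\{\psi>k\}}\frac V{d^2}\,dx\le\g\frac{\eps_0^2}kM+\g D .
\end{equation}

On $Y\cap\{V\le k\}$ we have $|w|^2\le3k$. So the first inequality in \eqref{gradpsi} gives
\[
k^{-2}|w|^2|\n\psi|^2\le\g\big(|\n u|^2+Vd^{-2}\big)\qquad\text{on } Y\cap\{V\le k\},
\]
with $\g$ independent of $k$. On $Y\cap\{V>k\}$ the left hand side is at most $\g k^{-2}(|\n u|^2+d^{-2})$. Using \eqref{bad}, \eqref{layer} and \eqref{hardy}, we conclude that
\begin{equation}\label{T}
T:=\int_Y\Big(|\n u|^2+\frac{|w|^2|\n\psi|^2}{k^2}\Big)dx+\int_{\Om_{r_1}\cap\{\psi>k\}}\frac V{d^2}\,dx
\le\g\Big(\frac1m+\frac{\eps_0^2}k\Big)M+\frac{\g D}{k^2}.
\end{equation}

\emph{Step 3: comparison above the level $k$.} Let
\[
\Phi(a)=\int_{\Om_a\cap\{\psi>k\}}|\n u|^2dx,\qquad \chi=\min\{(\psi-k)_+/k,\ 1\}.
\]
For $r\le a<a'\le r_1$ take $\zeta\in C_0^\infty(B_{a'})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_a$ and $|\n\zeta|\le2/(a'-a)$. The map
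\[
z=u-\zeta\chi w=(1-\zeta\chi)u+\zeta\chi h
\]
takes values in $\K$, has trace $g$, and equals $u$ outside $S=\Om_{a'}\cap\{\psi>k\}$. Its gradient is
\[
\n z=(1-\zeta\chi)\n u+\zeta\chi\n h-w\otimes(\chi\n\zeta+\zeta\n\chi).
\]
On $S\setminus Y$ we have $\chi=1$, and so $1-\zeta\chi=0$ on $(S\setminus Y)\cap B_a$. On $Y$ we have $|\n\chi|\le|\n\psi|/k$. Therefore \eqref{quasi} and \eqref{Vest} yield
\[
\Phi(a')\le\g\big(\Phi(a')-\Phi(a)\big)+\frac{\g R^n}{(a'-a)^2}+\g T .
\]
Taking $\g\ge1$, we rewrite this as $\Phi(a)\le(1-\g^{-1})\Phi(a')+R^n(a'-a)^{-2}+T$. Neither $k$ nor $T$ depends on $a$ or $a'$. So \eqref{iter} gives
\begin{equation}\label{high}
\Phi(r)\le\frac{\g R^n}{(s-r)^2}+\g T .
\end{equation}

\emph{Step 4: absorption.} By \eqref{gradpsi} and the definition of $T$, we have $E(r)\le\g\Phi(r)+\g T$. Combining this with \eqref{T}, \eqref{high} and $k\ge2^{-m-1}l$, we obtain
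\[
E(r)\le\g\Big(\frac1m+2^m\eps_0^2\Big)M+\g4^mD+\frac{\g R^n}{(s-r)^2}.
\]
Choose first $m$ and then $\eps_0$ so that \eqref{eps0} holds and the coefficient of $M$ is at most $\frac12$. Then
\[
E(r)\le\frac12E(s)+\frac{\g R^n}{(s-r)^2}+\g D\qquad\text{for all } R\le r<s\le2R .
\]
By \eqref{iter}, $E(3R/2)\le\g(R^{n-2}+D)$. This bounds the part of the integral in \eqref{mainest} where $\psi>l/2$. The remaining part is bounded by \eqref{low1} and \eqref{low2} with $r=R$, $s=3R/2$ and $k=l/2$.

If $\Om\subset B_R$, then all the cut-off functions are identically $1$ on $\Om$, and the terms containing $R^n$ do not appear.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{pf1}

\subsection{A Liouville theorem}

Write $\R^n_+=\{x_n>0\}$ and $B_R^+=B_R(0)\cap\R^n_+$. The next lemma is a variant of known results for constant data (cf.\ \cite{AL,MMS}). We include the proof because our blow-up limits are at first known to be minimizing only away from the boundary.

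\begin{lemma}\label{liou}
Let $U:\R^n_+\to\N$ be a minimizer in every ball compactly contained in $\R^n_+$. Suppose that $\int_{B_R^+}|\n U|^2\le CR^{n-2}$ for all $R>0$, and that the trace of $U$ on $\{x_n=0\}$ is a constant $b$. Then $U\equiv b$.
\end{lemma}

\begin{proof}
We first show that $U$ is a minimizer in every $B_R^+$. Let $v\in W^{1,2}(B_R^+,\N)$ have the same trace as $U$, and extend it by $U$ outside $B_R^+$. For small $t>0$ set
\[
z=U+\min\{(x_n/t-1)_+,\,1\}\,(v-U).
\]
Then $z-U$ has compact support in $\R^n_+$, and this support lies in a ball compactly contained in $\R^n_+$. The map $z$ is $\N$-valued outside $\Sigma_t=B_R^+\cap\{t<x_n<2t\}$. By the Poincar\'e inequality in the variable $x_n$,
\[
\int_{\Sigma_t}|\n z|^2dx\le\g\int_{B_R^+\cap\{x_n<2t\}}\big(|\n U|^2+|\n v|^2\big)dx\to0\qquad(t\to0).
\]
Lemma~\ref{proj} and the minimality of $U$ in that ball give
\[
\int_{B_R^+\cap\{x_n>t\}}|\n U|^2dx\le\int_{B_R^+}|\n v|^2dx+\g\int_{\Sigma_t}|\n z|^2dx .
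\]
Letting $t\to0$ proves the claim.

Let $\Theta(R)=R^{2-n}\int_{B_R^+}|\n U|^2$. Comparison with $U(Rx/|x|)$, for almost every $R$, gives the usual monotonicity inequality
\begin{equation}\label{mono}
\Theta(R)-\Theta(r)\ge\int_{B_R^+\setminus B_r^+}|x|^{-n}\,|x\cdot\n U|^2dx,\qquad 0<r<R .
\end{equation}
For some sequence $\lambda_j\to\infty$ the maps $U(\lambda_j\,\cdot)$ converge to a map $W$, weakly in $W^{1,2}(B_R^+)$ and strongly in $L^2(B_R^+)$ for every $R$. By (B), $W$ satisfies the hypotheses of the lemma. Hence it is a minimizer in $B_1^+$. Since $\Theta$ is bounded, \eqref{mono} shows that $W$ is homogeneous of degree zero. So $W\equiv b$ by (C). Now \eqref{cacc} gives $\Theta(\lambda_j)\to0$, and $\Theta\equiv0$ by monotonicity.
\end{proof}

\subsection{A criterion for regularity at a point}

The following criterion allows the set $Z_\eps$ to be nonempty near the point in question. This will be needed for Theorem~\ref{thm2}.

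\begin{proposition}\label{crit}
For every $\tau>0$ there is $\eps\in(0,1)$, depending only on $\tau$, $\Om$ and $\N$, such that the following holds. Let $u$ be a minimizer, let $x_0\in\Om$ and $r=d(x_0)$, and suppose that
\begin{equation}\label{small}
r\le\eps,\qquad \int_{Z_\eps\cap B_{r/\eps}(x_0)}\frac{dx}{d^2}\le\eps\,r^{n-2}.
\end{equation}
Then $x_0\notin\sing u$ and $|u(x_0)-h(x_0)|+r|\n u(x_0)|\le\tau$.
\end{proposition}

\begin{proof}
Suppose not. Then there are minimizers $u_j$ and points $x_j$ which satisfy \eqref{small} with $\eps=1/j$ and violate the conclusion. Apply a similarity of $\R^n$ which takes a point of $\partial\Om$ nearest to $x_j$ to the origin, and takes $x_j$ to $e_n$. We write $u_j,h_j,V_j,\psi_j$ for the functions in the new variables. Since $d(x_j)\to0$, the transformed domains $\Om^j$ converge to $\R^n_+$ locally in $C^1$.

By \eqref{harn} and \eqref{small}, on each compact subset of $\R^n_+$ we have $V_j\le\g_0j^{-2}$ for large $j$. By \eqref{Vest}, after passing to a subsequence, $h_j$ converges locally uniformly in $\R^n_+$ to a constant $b\in\N$. By \eqref{univ} and (B), we may also assume that $u_j\to U$ strongly in $W^{1,2}_{\rm loc}(\R^n_+)$, and that $u_j$ and $\n u_j$ converge almost everywhere. The limit $U$ is a minimizer in every ball compactly contained in $\R^n_+$, and
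\begin{equation}\label{psilim}
\psi_j\to|U-b|^2\quad\text{a.e.\ in }\R^n_+ .
\end{equation}

Fix $R>0$. We apply Lemma~\ref{main} in the original variables. Since $Z_{\eps_0}\subset Z_{1/j}$ for large $j$, \eqref{small} gives
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\int_{\Om^j\cap B_R(0)\cap\{\psi_j>0\}}\big(|\n u_j|^2+|\n\psi_j|^2\big)dx\le\g R^{n-2}.
\end{equation}
At almost every point where $U\ne b$ we have $\psi_j>0$ for large $j$, by \eqref{psilim}. Also $\n U=0$ almost everywhere on $\{U=b\}$. So Fatou's lemma yields
\[
\int_{B_R^+}|\n U|^2dx\le\g R^{n-2}.
\]
The functions $(\psi_j)_+$, extended by zero outside $\Om^j$, are bounded in $W^{1,2}(B_R(0))$ by \eqref{limsup}. Hence the extension of $|U-b|^2$ by zero belongs to $W^{1,2}(B_R(0))$. As $R$ is arbitrary, $U$ has trace $b$ on $\{x_n=0\}$.

By Lemma~\ref{liou}, $U\equiv b$. Therefore $u_j\to b$ strongly in $W^{1,2}(B_{1/2}(e_n))$. By (A), for large $j$ the map $u_j$ is smooth in $B_{1/4}(e_n)$, and $\n u_j\to0$ uniformly there. It follows that $|u_j(e_n)-h_j(e_n)|+|\n u_j(e_n)|\to0$, which contradicts the choice of $u_j$ and $x_j$.
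\end{proof}

\subsection{Completion of the proof}

In a bounded $C^2$ domain the Poisson kernel satisfies (see \cite{Wi})
\begin{equation}\label{poisson}
\frac{d\omega_x}{d\sigma}(y)\le\g\,\frac{d(x)}{|x-y|^n}.
\end{equation}
For $x\in\Om$ let $\hat x\in\partial\Om$ be a nearest point. Given $K\ge2$, write $\Gamma^x=\Gamma_{Kd(x)}(\hat x)$. By \eqref{poisson}, the kernel is at most $\g d(x)^{1-n}$, and $\omega_x(\partial\Om\setminus\Gamma^x)\le\g/K$. Recall that $g$ is bounded. So for each $\eps>0$ we can fix $K=K(\eps,\Om,\N)$ such that \eqref{V} gives, for all $\delta\ge0$,
\begin{equation}\label{Vgap}
V(x)\le\frac{\eps^2}4+\frac{\delta^2}2+\frac{\g}{d(x)^{2n-2}}
\iint_{\{(y,z)\in\Gamma^x\times\Gamma^x\,:\,|g(y)-g(z)|>\delta\}}|g(y)-g(z)|\,d\sigma(y)\,d\sigma(z).
\end{equation}

Let $\eps$ be given by Proposition~\ref{crit}, and let the hypotheses of Theorem~\ref{thm1} hold. If $x\in\Om\cap B_{\rho/K}(y_0)$, then $\hat x\in\Gamma_\rho(y_0)$ and $Kd(x)\le\rho$. So \eqref{Vgap} with $\delta=0$ gives
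\[
V(x)\le\frac{\eps^2}4+\g K^{2n-2}\eta .
\]
Choose $\eta\le\eps/(2K)$ so small that the right hand side is at most $\eps^2$. Then $Z_\eps$ does not meet $B_{\rho/K}(y_0)$.

If $x_0\in\Om\cap B_{\eta\rho}(y_0)$ and $r=d(x_0)$, then $r\le\eta\rho\le\eps$ and $B_{r/\eps}(x_0)\subset B_{\rho/K}(y_0)$. Thus \eqref{small} holds, and Proposition~\ref{crit} gives the assertion of the theorem. \qed

\section{Proof of Theorem~\ref{thm2}}\label{pf2}

For $\eps>0$ set
\[
I_\eps=\int_{Z_\eps}\frac{dx}{d(x)^3}.
\]
This quantity is nonincreasing in $\eps$.

\begin{lemma}\label{gap}
For every $\eps>0$ we have $I_\eps\le C\,\G_\eps(g)$, where $C=C(\eps,\Om,\N)$.
\end{lemma}

\begin{proof}
Take $\delta=\eps$ in \eqref{Vgap}. For $x\in Z_\eps$ we get
\[
1\le\frac{C}{d(x)^{2n-2}}\,(\sigma\times\sigma)\big(\{(y,z)\in\Gamma^x\times\Gamma^x:|g(y)-g(z)|>\eps\}\big).
\]
If $y,z\in\Gamma^x$, then $\max\{|x-y|,|y-z|\}\le2Kd(x)$. Multiplying by $d(x)^{-3}$ and integrating over $Z_\eps$, we obtain
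\[
I_\eps\le C\iint_{\{|g(y)-g(z)|>\eps\}}\int_{\R^n}\frac{dx}{\max\{|x-y|,|y-z|\}^{2n+1}}\,d\sigma(y)\,d\sigma(z).
\]
The inner integral is a constant multiple of $|y-z|^{-n-1}$.
\end{proof}

From now on $\eps$ is the number given by Proposition~\ref{crit} for $\tau=1$. It depends only on $\Om$ and $\N$.

\begin{lemma}\label{near}
$\Hm^{n-3}(\sing u\cap\{d\le\eps\})\le\g I_\eps$.
\end{lemma}

\begin{proof}
By the Vitali covering lemma there are points $x_i\in\sing u\cap\{d\le\eps\}$, with $r_i=d(x_i)$, such that the balls $B_{r_i/20}(x_i)$ are disjoint and the balls $B_{r_i/4}(x_i)$ cover $\sing u\cap\{d\le\eps\}$. Since $x_i$ is singular, the second inequality in \eqref{small} fails at $x_i$. Together with (D) and \eqref{univ}, this gives
\[
\Hm^{n-3}(\sing u\cap\{d\le\eps\})\le\g\sum_ir_i^{n-3}
\le\g\int_{Z_\eps}\bigg(\sum_{i\,:\,|x-x_i|<r_i/\eps}\frac1{r_i}\bigg)\frac{dx}{d(x)^2}.
\]
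Fix $x$. Every index in the inner sum satisfies $d(x)\le r_i+r_i/\eps$, and so $r_i\ge\eps d(x)/2$. Because the balls $B_{r_i/20}(x_i)$ are disjoint, at most $\g$ of these radii lie in any one interval $(2^{-j-1},2^{-j}]$. Hence the inner sum is at most $\g/d(x)$.
\end{proof}

\begin{lemma}\label{far}
There is $\delta\in(0,\eps]$, depending only on $\Om$ and $\N$, such that $I_\delta\le\delta$ implies $\sing u\cap\{d\ge\eps\}=\emptyset$.
\end{lemma}

\begin{proof}
Otherwise there are minimizers $u_j$ with $I_{1/j}\le1/j$, and points $x_j\in\sing u_j$ with $d(x_j)\ge\eps$. By the last assertion of Lemma~\ref{main}, $\int_\Om|\n(\psi_j)_+|^2\le\g/j$ for large $j$. Hence $(\psi_j)_+\to0$ in $L^2(\Om)$. By \eqref{harn} and \eqref{Vest}, $V_j\to0$ and $\n h_j\to0$ locally uniformly in $\Om$. Since $|u_j-h_j|^2\le(\psi_j)_++V_j$, we get
\[
\int_{B_{\eps/2}(x_j)}|u_j-h_j(x_j)|^2dx\to0 .
\]
By \eqref{cacc} and (A), $u_j$ is smooth near $x_j$ for large $j$. This is a contradiction.
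\end{proof}

By (D) and \eqref{univ}, every minimizer satisfies $\Hm^{n-3}(\sing u\cap\{d\ge\eps\})\le\g$. By Lemma~\ref{far}, this measure is zero unless $I_\delta>\delta$. So in all cases it is at most $\g I_\delta/\delta$. Since $I_\eps\le I_\delta$, Lemmas~\ref{near} and~\ref{gap} give
\[
\Hm^{n-3}(\sing u)\le\g I_\delta\le\g\,\G_\delta(g).
\]
Theorem~\ref{thm2} is proved. \qed

\section{Examples of application}\label{appl}

The first application makes Corollary~\ref{cor} quantitative. In particular, it covers H\"older data of arbitrarily small exponent.

\begin{proposition}
Let $u$ be a minimizer with $g\in\mathrm{VMO}$. Then there is a constant $C$ such that
\begin{equation}\label{pointwise}
|u-h|\le2\kappa V+Cd\qquad\text{a.e.\ in }\Om .
\end{equation}
If $g\in C^{0,\alpha}(\partial\Om)$ for some $\alpha\in(0,1)$, then $u$ is of class $C^{0,\alpha}$ in a neighbourhood of $\partial\Om$ in $\overline\Om$.
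\end{proposition}

\begin{proof}
Near $\partial\Om$ the function $d$ is of class $C^2$, with $|\Delta d|\le A$ for some $A>0$. By Corollary~\ref{cor} we can choose $t\le1/(2A)$ so that, on $\{0<d\le t\}$, this bound holds, $u$ is smooth, and $|w|\le1/(4\kappa)$. In $\{0<d<t\}$ we then have $\Delta\psi\ge\frac12|\n u|^2$ by Lemma~\ref{sub}, and $\Delta|w|\ge-\kappa|\n u|^2$ by Kato's inequality. Hence
\[
\Psi=|w|+2\kappa\psi
\]
is subharmonic there. It is bounded, and it tends to zero at $\partial\Om$ by Corollary~\ref{cor} and \eqref{Vgap}. In the same set the function $d-Ad^2$ is superharmonic and lies between $d/2$ and $d$. The maximum principle gives $\Psi\le Cd$. Since $\Psi\ge|w|-2\kappa V$, this proves \eqref{pointwise} for $d\le t$. For $d>t$ it holds because $w$ is bounded.

Let $g\in C^{0,\alpha}$. By \eqref{poisson},
\[
|h(x)-g(\hat x)|+V(x)\le\g\int|g-g(\hat x)|\,d\omega_x\le Cd(x)^\alpha .
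\]
So \eqref{pointwise} gives $|u-g(\hat x)|\le Cd(x)^\alpha$ in $B_{d(x)}(x)$. By \eqref{cacc} and (A), $|\n u|\le Cd^{\alpha-1}$ near $\partial\Om$, which implies the H\"older continuity.
\end{proof}

The second application concerns Sobolev data. The bound below was proved in \cite{MMS} for $s>\frac12$ and $sp=n-1$. There it is asked whether $sp=2$ suffices in all dimensions, and it is shown that for $n=3$ the bound fails when $sp<2$.

\begin{proposition}
Let $0<s\le1$ and $sp=2$. If $s=1$, assume that $\partial\Om$ is connected. Then every minimizer with $g\in W^{s,p}(\partial\Om)$ satisfies
\[
\Hm^{n-3}(\sing u)\le C(s,\Om,\N)\,[g]^p_{W^{s,p}(\partial\Om)} .
\]
\end{proposition}

\begin{proof}
Let $\delta$ be as in Theorem~\ref{thm2}. For $s<1$ we have
\[
\G_\delta(g)\le\delta^{-p}\iint\frac{|g(y)-g(z)|^p}{|y-z|^{n-1+sp}}\,d\sigma(y)\,d\sigma(z)=\delta^{-p}[g]^p_{W^{s,p}(\partial\Om)} .
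\]
For $s=1$ we use a maximal function argument, as in \cite{Ng}. Let $F$ be the Hardy--Littlewood maximal function of the tangential gradient of $g$. Then $|g(y)-g(z)|\le\g|y-z|(F(y)+F(z))$ for almost all $y,z$. So $|g(y)-g(z)|>\delta$ forces $|y-z|>\delta/(2\g F(y))$, or the same inequality with $F(z)$. Integrating in the other variable, we find
\[
\G_\delta(g)\le\g\delta^{-2}\int_{\partial\Om}F^2d\sigma\le\g\delta^{-2}[g]^2_{W^{1,2}(\partial\Om)} .
\]
In both cases the assertion follows from Theorem~\ref{thm2}.
\end{proof}

\end{document}
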